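\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\dt}{\partial_t}

\title{Ricci flow from spaces with iterated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Ricci flow out of compact spaces with iterated conical singularities whose tangent cones are non-negatively curved. The strata may have any dimension and may meet, the cones are approached only in the bi-Lipschitz sense, and no curvature bound is imposed on the space. The solution lives on an orbifold homeomorphic to the space, has curvature at most $C/t$, is unique in a natural class, and has expanding solitons as tangent flows. Under a Dini condition in codimension two, it also inherits lower curvature bounds from the regular set. Existence and uniqueness hold more generally for compact spaces that are locally almost isometric to initial data of non-collapsed, non-negatively curved Ricci flows.
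\end{abstract}

\maketitle

\section{Introduction}

Hamilton \cite{H} proved that every smooth metric on a closed manifold is the initial value of a unique solution of the Ricci flow equation
\begin{equation}
\dt g(t)=-2\Ric(g(t)).
\end{equation}
His lower bound for the lifespan depends on the curvature, so singular initial data require a substitute for a curvature bound. One substitute is a lower curvature bound together with non-collapsing \cite{ST,BCRW}. Another is $C^0$ closeness to a smooth metric \cite{Si,KoL}. A space with conical singularities need have neither property.

Gianniotis and Schulze \cite{GS} constructed a flow out of spaces with isolated singularities modelled on non-negatively curved cones, by gluing in Deruelle's expanders \cite{De}. Lavoyer \cite{Lav} treated singularities along a closed curve. There the metric is asymptotic, in a weighted $C^4$ norm, to the product of a line and a cone over a smooth sphere with $\Rm\ge1$. Chan, Lai and Lee \cite{CLaiL} obtained lower curvature bounds for isolated singularities with a polynomial rate, and iterated their construction on certain multiply warped products. Non-negatively curved polyhedral spaces were smoothed in dimension three by Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS}, and recently in all dimensions by Bamler and Cabezas-Rivas \cite{BCR}, which settled Petrunin's smoothing conjecture. Two other recent results are essential for us. Chan, Lavoyer and Lee \cite{CLL} constructed expanders out of smooth cones of non-negative complex sectional curvature, and Flower, Lee and Schulze \cite{FLS} proved that a flow with $\sec\ge0$ and $|\Rm|\le C/t$ is determined by its initial distance.

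We treat singular strata of all dimensions, with singular links, and without derivative or curvature assumptions on the space itself.

\textbf{Main statement.} A homeomorphism has \emph{distortion} at most $\e$ if it and its inverse are $(1+\e)$-Lipschitz. We write $C(L)$ for the metric cone over $L$ and $o$ for its vertex.

\begin{defn}\label{def:conical}
An \emph{iterated conical space} of dimension one is a circle. One of dimension $n\ge2$ is a compact length space $(Z,d)$ with closed subsets $\emptyset=Z_{-1}\subset Z_0\subset\dots\subset Z_{n-2}=\Sigma$ as follows.
\begin{enumerate}
\item $Z\setminus\Sigma$ is locally isometric to a smooth Riemannian $n$-manifold, with metric $g_Z$.
\item Each $p\in Z_k\setminus Z_{k-1}$ has a \emph{link} $L_p$, which is an iterated conical space of dimension $n-k-1$. There is a homeomorphism $\phi_p$ from a ball about the origin of $C_p=\R^k\times C(L_p)$ onto a neighbourhood of $p$, with $\phi_p(0)=p$ and with $\phi_p^{-1}(Z_k)$ equal to the part of $\R^k\times\{o\}$ in that ball. Its distortion $\omega_p(r)$ on $B(0,r)$ tends to $0$ as $r\to0$.
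\end{enumerate}
We call $Z$ \emph{Dini} if there is a positive non-decreasing $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$ such that, for each $p\in Z_{n-2}\setminus Z_{n-3}$, the map $\phi_p$ is a diffeomorphism off $\Sigma$ and $\omega_p=O(\omega)$.
\end{defn}

The Dini condition concerns only the stratum of codimension two, and H\"older rates satisfy it. Let $\I$ be the curvature operator of the unit sphere. We use the cones of curvature operators
\[
\cC_{\rm cos}\subset\cC_{\rm op}\subset\cC_{\rm PIC2}\subset\cC_{\rm PIC1}.
\]
The first (non-negative cosectional curvature) is generated by the operators $\sigma\otimes\sigma$ with $\sigma$ a simple bivector. The others are those of non-negative curvature operator, non-negative complex sectional curvature, and weakly PIC1 curvature. All four are preserved by Ricci flow \cite{BW,Br}. The letter $\cC$ denotes one of the first three.

\begin{defn}
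$Z$ has \emph{$\cC$-curved cones} if each link of dimension one has length at most $2\pi$, and each link of higher dimension is Dini, satisfies $\Rm-\I\in\cC$ on its regular set, and has $\cC$-curved cones.
\end{defn}

Throughout, orbifolds are effective, and their orbifold points form a set of codimension at least three.

\begin{defn}\label{def:sol}
A \emph{solution out of} a compact length space $(Z,d)$ is an orbifold structure on the topological space $Z$ together with a Ricci flow $g(t)$, $t\in(0,T]$, such that
\begin{gather}
|\Rm|\le C/t,\qquad \Vol_{g(t)}B_{g(t)}(x,\sqrt t)\ge t^{n/2}/C,\qquad \sec\ge-o(1)/t,\label{S1}\\
|d_{g(t)}-d|\le o(1)\,d+C\sqrt t.\label{S2}
\end{gather}
Here $C$ is a constant and $o(1)\to0$ uniformly as $t\to0$.
\end{defn}

\begin{thm}\label{main}
Let $Z$ be an iterated conical space of dimension $n\ge2$ with $\cC$-curved cones. Then there is a solution $g(t)$ out of $Z$, and it has the following properties.
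\begin{enumerate}
\item Any two solutions out of $Z$ have the same orbifold structure and agree while both exist.
\item The smooth structure on $Z\setminus\Sigma$ is the given one, and $g(t)\to g_Z$ there in $C^\infty_{loc}$.
\item If $t_i\to0$ and $p_i\to p$ in $Z_k\setminus Z_{k-1}$, then $(Z,t_i^{-1}g(t_it),p_i)$ converges smoothly to the product of $\R^k$ and an expanding soliton out of $C(L_p)$ with $\Rm\in\cC$.
\item If all links and iterated links of dimension at least two are simply connected, the orbifold is a manifold.
\item Suppose that $Z$ is Dini and $\Rm(g_Z)-\kappa\I\in\cC'$ on $Z\setminus\Sigma$, where $\cC'=\cC$, or $\cC'=\cC_{\rm PIC1}$ and $n\ge3$. If $\kappa\ge0$, then $\Rm(g(t))-\kappa\I\in\cC'$ for all $t$. If $\kappa<0$, then $\Rm(g(t))+C\,\I\in\cC'$ for a constant $C$ independent of $t$.
\end{enumerate}
\end{thm}

\begin{rem}
The theorem of \cite{Lav} is the case where $\Sigma$ is a closed curve and the link is a smooth sphere. Even there, uniqueness and the removal of the four derivatives are improvements. The hypothesis on the links with $\cC=\cC_{\rm PIC2}$ is exactly what makes the regular parts of the cones weakly PIC1. Part (5) applies to Euclidean, spherical and hyperbolic polyhedral Alexandrov spaces without boundary. In the Euclidean case it recovers the smoothing theorem of \cite{BCR}. We know that work through the account in \cite{FLS}, and we claim no priority for the polyhedral case or for the idea of inducting over links.
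\end{rem}

\begin{rem}
One would like to delete the word ``Dini'' everywhere, and we have not been able to do so. It enters only in Lemma \ref{remove}, where a quadratic error term is critical in codimension two. Parts (1)--(4) need no rate on $Z$ itself, and hence no rate at all when the links are smooth.
\end{rem}

Existence and uniqueness do not use the stratification. They follow from a more general result.

\begin{defn}
An \emph{$A$-model} is a complete Ricci flow $(N,\bar g(t))_{t>0}$ on a connected $n$-orbifold with $\sec\ge0$, $|\Rm|\le A/t$ and $\Vol_{\bar g(t)}B_{\bar g(t)}(x,r)\ge r^n/A$ for all $x,r,t$. Its \emph{initial space} is $(N,d_0)$, where $d_0=\lim_{t\to0}d_{\bar g(t)}$. A compact length space $Z$ is \emph{locally modelled} if there is an $A$ such that, for every $\e>0$, each point has an open neighbourhood that is homeomorphic, with distortion at most $\e$, to an open subset of the initial space of an $A$-model.
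\end{defn}

\begin{thm}\label{general}
Every locally modelled space $Z$ has a unique solution $g(t)$ out of it. The solution converges smoothly to the initial metric wherever $Z$ is a smooth Riemannian manifold. If $t_i\to0$ and $(Z,t_i^{-1/2}d,p_i)\to(X,x)$, then $(Z,t_i^{-1}g(t_it),p_i)$ converges to the unique model with initial space $X$. This model is an expanding soliton if $X$ is a cone.
\end{thm}

For example, graphs of Lipschitz convex functions are initial spaces of models, by mollification and \cite{BCRW}. So Theorem \ref{general} applies to the boundary of any convex body, with the metric changed by any positive continuous conformal factor. The singular points of such a space can be dense.

We build the approximations by gluing time-$\tau$ slices of the local models. The uniqueness theorem of \cite{FLS} makes these slices almost isometric on overlaps, whatever the singular set looks like. A local stability estimate then keeps the flow of the glued metric close to every model for a definite time. For Theorem \ref{main} it remains to show that the cones $C_p$ are initial spaces. We prove this together with part (5), by induction on the dimension: a link is smoothed with its curvature bound, and the cones over the smoothings are resolved by expanders.

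\textbf{Outline.} Section \ref{sec:pre} introduces the model class and proves the gluing lemma. Section \ref{sec:stab} contains the stability estimate, and Section \ref{sec:unif} the resulting uniform estimates. Theorem \ref{general} is proved in Section \ref{sec:sol}, and Theorem \ref{main} in Section \ref{sec:cones}.

\section{Preliminaries}\label{sec:pre}

Unless stated otherwise, constants $C,c>0$ depend only on $n$ and $A$. The symbol $\Psi(\delta)$ denotes a quantity with the same dependence that tends to $0$ with $\delta$. All of these may change from line to line. We write $R$ for scalar curvature, $\mu_t$ for volume at time $t$, and $\|h\|_m=\sum_{j\le m}t^{j/2}|\nabla^jh|$ for the pointwise scale-invariant $C^m$ norm at time $t$.

We use the following known results.
\begin{enumerate}
\item[(F1)] Short-time existence, Shi's estimates, the maximum principle, Hamilton's compactness theorem (under a lower volume bound) and the soul theorem hold for orbifolds \cite{KL}. A distance-preserving homeomorphism of Riemannian orbifolds is a smooth isometry \cite{Lan}.
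\item[(F2)] \cite[Theorem 1.1]{FLS} Consider two complete Ricci flows on manifolds, defined for $t\in(0,T]$, with $\sec\ge0$ and $|\Rm|\le A/t$. Every isometry between their limiting distances at $t=0$ is a diffeomorphism and an isometry at all times.
\item[(F3)] \cite[Theorem 2]{BCRW}, rescaled and combined with \cite{CZ}. A complete Ricci flow on a manifold, defined for $t>0$, with $\Rm\in\cC_{\rm PIC2}$, curvature bounded on compact time intervals, and $\Vol B(x,r)\ge vr^n$ for all $x,r,t$, satisfies $|\Rm|\le A(n,v)/t$.
\item[(F4)] \cite[Theorem 1.2]{CLL} If $h$ is a smooth metric on $S^m$, $m\ge2$, with $\Rm(h)-\I\in\cC_{\rm PIC2}$, there is a gradient expanding soliton with $\Rm\in\cC_{\rm PIC2}$ and asymptotic cone $C(S^m,h)$. Its flow is a model with initial space $C(S^m,h)$.
\end{enumerate}

\subsection{Models}
For a model we write $d_t=d_{\bar g(t)}$, and $B(x,r)$ denotes a $d_0$-ball.

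Every model is a quotient $N=\tilde N/\Gamma$, where $\tilde N\cong\R^n$ is a model and $\Gamma$ is a finite group of isometries. Indeed, Busemann functions are constant on a soul, so all rays from a point of the soul are normal to it. By Euclidean volume growth their directions have positive measure. Hence the soul is a point. The volume bound gives $|\Gamma|\le C$, and $\tilde N$ has injectivity radius at least $c\sqrt t$.

The standard distance estimate \cite[Lemma 3.1]{ST} gives
\begin{equation}\label{dist}
d_0-C\sqrt t\le d_t\le d_0.
\end{equation}
Since $d_0\le d_s+C\sqrt s\le(t/s)^Cd_t+C\sqrt s$ for $s\le t$, we also have
\begin{equation}\label{holder}
d_t(x,y)\le\delta\sqrt t\quad\Longrightarrow\quad d_0(x,y)\le\Psi(\delta)\sqrt t .
\end{equation}
By (F1), a sequence of pointed $A$-models subconverges smoothly to an $A$-model. By \eqref{dist}, the initial distances converge locally uniformly along with it.

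\begin{lem}\label{rigid}
An isometry between the initial spaces of two models is a smooth isometry at all times.
\end{lem}

\begin{proof}
Identify both initial spaces with $X$, an $n$-dimensional Alexandrov space of non-negative curvature. Let $S\subset X$ be the union of the two sets of orbifold points.

We claim that $S$ has Hausdorff dimension at most $n-3$. This bound holds for the set of points whose tangent cone does not split off $\R^{n-2}$ \cite[\S10]{BGP}. Suppose the tangent cone at an orbifold point does split off $\R^{n-2}$, and blow up the corresponding flow there. We obtain a model with an orbifold point, whose time slices have asymptotic cones splitting off $\R^{n-2}$. By Toponogov's splitting theorem the slices split off $\R^{n-2}$ too. The orbifold points then have codimension at most two, which is excluded.

The preimage $\tilde S\subset\tilde N$ is closed and has dimension at most $n-3$ for $d_0$, hence also for $d_1$. So $\tilde N\setminus\tilde S$ is simply connected, and it is the universal cover of $X\setminus S$. The same holds for the second model $N'$. The identity therefore lifts to an equivariant homeomorphism of the two covers, which is a local isometry of the initial distances. Almost every pair of points is joined by a minimising geodesic that avoids $\tilde S$ \cite[Theorem 3.9]{CC}, and likewise in $\tilde N'$. So the lift extends to an isometry of the initial spaces of $\tilde N$ and $\tilde N'$. Now apply (F2).
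\end{proof}

\begin{lem}\label{weight}
Consider a model, with $d=d_0$, or a solution out of $(Z,d)$. In the second case $C$ depends on the solution. For each point $x$ there is a smooth function $\rho$ on space-time with
\[
|\rho(\cdot,t)-d(x,\cdot)|\le C\sqrt t,\qquad|\nabla\rho|\le C,\qquad|\dt\rho|+|\nabla^2\rho|\le C/\sqrt t.
\]
\end{lem}

\begin{proof}
At time $t_j=4^{-j}$, take a partition of unity $\{\chi_a\}$ subordinate to balls of radius $2^{-j}$ with centres $y_a$, with bounded overlap and $|\nabla^i\chi_a|\le C2^{ij}$ for $i\le2$. Put $\rho_j=\sum_ad(x,y_a)\chi_a$. The coefficients of overlapping terms differ by at most $C2^{-j}$. So $\rho_j$ satisfies the spatial bounds for $t\in[t_{j+1},t_{j-1}]$, and $|\rho_j-\rho_{j+1}|\le C2^{-j}$. Interpolate in time.
\end{proof}

\subsection{The model class}
Let $(Z,d)$ be a metric space. We consider triples $(M,g,\pi)$, where $(M,g)$ is a Riemannian orbifold, possibly incomplete or disconnected, and $\pi:M\to Z$ is a map, possibly discontinuous. Points of $\pi^{-1}(U)$ are said to lie \emph{over} $U$.

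\begin{defn}
For $U\subset Z$, a triple belongs to $\cM(\delta,1,U)$ if for every $z\in U$ there are an $A$-model $N$, a point $y\in N$ and an embedding $\psi:B(y,1/\delta)\to M$ such that:
\begin{enumerate}
\item $\|\psi^*g-\bar g(1)\|_{\lceil1/\delta\rceil}\le\delta$;
\item $d(\pi\psi(y),z)\le\delta$, and $|d(\pi\psi(a),\pi\psi(b))-d_0(a,b)|\le\delta$ for all $a,b$;
\item the image of $\pi\psi$ comes within $\delta$ of every point of $B(z,1/2\delta)$, and the image of $\psi$ contains all points over $B(z,1/2\delta)$.
\end{enumerate}
The class $\cM(\delta,\tau,U)$ is defined by applying this to $\tau^{-1}g$ and $\tau^{-1/2}d$.
\end{defn}

\begin{lem}\label{compare}
Let $(M,g,\pi)$ and $(M',g',\pi')$ belong to $\cM(\delta,\tau,U)$, with $\delta$ small. Then there are $\eta=\Psi(\delta)$, an open set $O\supset\pi^{-1}(U)$ and an embedding $F:O\to M'$ such that
\[
F(O)\supset\pi'^{-1}(U),\qquad\|F^*g'-g\|_{\lceil1/\eta\rceil}\le\eta,\qquad d(\pi'F,\pi)\le\eta\sqrt\tau .
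\]
\end{lem}

\begin{proof}
Let $\tau=1$. We first find such a map $F_z$ over $B(z,1/\Psi(\delta))$ for each $z\in U$. Consider a sequence of counterexamples with $\delta\to0$. The two pointed models subconverge, and by (2) and (3) the maps $\pi\psi$ and $\pi'\psi'$ induce an isometry of the limiting initial spaces. By Lemma \ref{rigid} it is a smooth isometry at time $1$. Composing it with the convergence maps and with $\psi^{-1}$ and $\psi'$ gives the required map, a contradiction.

Next we patch these maps together, as in the proof of the Cheeger--Gromov compactness theorem. Let $\{z_a\}$ be a maximal $1$-separated subset of $U$ and put $F_a=F_{z_a}$. Choose functions $0\le\chi_a\le1$ on $M$ with bounded derivatives, equal to $1$ over $B(z_a,2)$ and supported over $B(z_a,3)$. This is possible by \eqref{holder}, and the supports have bounded overlap.

On an overlap, $F_bF_a^{-1}$ is almost isometric and moves points by at most $\Psi(\delta)$. A local isometry of $\tilde N$ covering the identity of $N$ is the restriction of an element of $\Gamma$. By compactness, $F_bF_a^{-1}$ therefore has local lifts that are $\Psi(\delta)$-close to the identity in each fixed $C^m$ norm. Such a lift is unique, because $|\Gamma|\le C$ prevents a non-trivial element from being $C^1$-close to the identity. Thus $F_b=\exp(V_{ab})\circ F_a$ for a small smooth orbifold vector field $V_{ab}$.

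On $O=\{\sum\chi_b>1/2\}$, let $F$ be the centre of mass of these nearby lifts, with weights $\chi_a/\sum\chi_b$. It is independent of all choices and is $\Psi(\delta)$-close in $C^m$ to each $F_a$ on the support of $\chi_a$. This gives the two estimates. If $F(x)=F(x')$, then $x$ and $x'$ are close, so they lie in a region where $F$ is $C^1$-close to a single embedding $F_a$. Hence $x=x'$. The same closeness gives $F(O)\supset\pi'^{-1}(U)$.
\end{proof}

\begin{lem}\label{glue}
Let $Z$ be compact. If $\cM(\delta,\tau,U_1)$ and $\cM(\delta,\tau,U_2)$ are non-empty, then so is $\cM(\Psi(\delta),\tau,U_1\cup U_2)$.
\end{lem}

\begin{proof}
Let $\tau=1$, let $(M_j,g_j,\pi_j)$ be the two triples, and put $\Lambda=\delta^{-1/2}$. The $j$-th triple belongs to $\cM(\Psi(\delta),1,B(U_j,3\Lambda))$. Let $F:O\to M_2$ be given by Lemma \ref{compare} for $U=B(U_1,3\Lambda)\cap B(U_2,3\Lambda)$. Let $O_j\subset M_j$ be the open $1$-neighbourhood of $\pi_j^{-1}B(U_j,\Lambda)$. It lies over $B(U_j,2\Lambda)$.

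Identify $x\in O_1\cap O$ with $F(x)$ whenever $F(x)\in O_2$. This relation is closed in $O_1\times O_2$. Indeed, if $x_i\to x\in O_1$ and $F(x_i)\to x'\in O_2$, then $\pi_1(x)$ is close to $\pi_2(x')$. So $\pi_1(x)\in U$, whence $x\in O$ and $F(x)=x'$. The quotient is therefore a Hausdorff orbifold.

Take cut-off functions $\chi_j$ with bounded derivatives, compactly supported in $O_j$ and equal to $1$ over $B(U_j,\Lambda/2)$. On the open set $\{\chi_1+\chi_2>0\}$ put $g=(\chi_1g_1+\chi_2g_2)/(\chi_1+\chi_2)$. Put $\pi=\pi_1$ on $O_1$ and $\pi=\pi_2$ elsewhere. Over $B(U_j,\Lambda/4)$ the new orbifold is contained in $O_j$, and $(g,\pi)$ is $\Psi(\delta)$-close to $(g_j,\pi_j)$ there.
\end{proof}

If $Z$ is a compact length space and $(M,g,\pi)\in\cM(\delta,\tau,Z)$ with $\delta$ small, then $M$ is compact and connected, and
\begin{equation}\label{chain}
|d_g(x,x')-d(\pi x,\pi x')|\le\Psi(\delta)\,d(\pi x,\pi x')+C\sqrt\tau .
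\end{equation}
To see this, let $\tau=1$. If either distance is at most $2\delta^{-1/2}$, the two differ by at most $C$, by \eqref{dist}. In general, divide a minimising geodesic of $M$, or of $Z$, into pieces of length about $\delta^{-1/2}$.

\section{Stability of the models}\label{sec:stab}

Fix an $A$-model. We call $h$ a \emph{perturbation} if $\hat g=\bar g+h$ solves the Ricci--DeTurck equation
\[
\dt\hat g=-2\Ric(\hat g)+\mathcal L_W\hat g,\qquad W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\bar\Gamma^k_{ij}).
\]
In a moving orthonormal frame of $\bar g$ this reads
\begin{equation}\label{rdt}
(\dt-\Delta)h=2\Rm(h)+\operatorname{div}(\mathcal A(h)\nabla h)+\mathcal B(h)(\nabla h,\nabla h)+\mathcal D(h)\Rm ,
\end{equation}
where $\mathcal A=O(|h|)$, $\mathcal B$ and $\mathcal D=O(|h|^2)$ are smooth, and all geometric quantities refer to $\bar g$.

We recall the standard local estimates, which follow from \cite{Sh,Si} and linear parabolic theory. Let $h_1,h_2$ be perturbations with $|h_j|\le\delta_1(n)$ on $P=B(x,C\sqrt t)\times[\tau,t]$, and put $v=h_1-h_2$. If $t\ge2\tau$, then $\|v\|_m(x,t)\le C_m\sup_P|v|$ for all $m$. If $t<2\tau$ and $\|h_j(\tau)\|_{20}\le\delta_1$, the same holds for $m\le10$ after adding $C\sup\|v(\tau)\|_{20}$ to the right side.

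Global $L^\infty$ stability of non-negatively curved flows is known \cite{KoL,DL,CLaiL,CLL}. We need a local version in which the initial data enter through an integral norm. Inequality \eqref{alg} below, and the control of $\iint R$ by the loss of volume, are taken from \cite{DL,CLL}.

\begin{lem}\label{quarter}
There are $q\in(1,2)$, $\delta_0\le\delta_1$, $\Lambda$ and $C$, depending on $n$ and $A$, with the following property. Let $h_1,h_2$ be perturbations on $P=B\times[\tau,t]$, where $B=B(x,\Lambda\sqrt t)$, with $|h_j|\le\delta_0$. Put $v=h_1-h_2$.
\begin{enumerate}
\item[(a)] If $t\ge2\tau$, then $|v|(x,t)\le\frac14\sup_P|v|+C\big(t^{-n/2}\int_B|v(\tau)|^qd\mu_\tau\big)^{1/q}$.
\item[(b)] If $\|h_j(\tau)\|_{20}\le\delta_0$ and $\|v(\tau)\|_{20}\le\e$ on $B$, then $|v|(x,t)\le\frac14\sup_P|v|+C\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t=1$. The constants in this proof do not depend on $q$, $\Lambda$ or $\delta_0$. Let $\rho$ be given by Lemma \ref{weight}, and put $G=e^{-\rho}\zeta(\rho-\Lambda)^2$. Here $\zeta$ is a fixed cut-off function, chosen so that $G$ is supported in $B$ and equals $e^{-\rho}$ on $B(x,\Lambda-C)$. At time $s$,
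\[
|\partial_sG|+|\Delta G|+|\nabla G|^2/G\le Cs^{-1/2}(G+e^{-\Lambda}1_B).
\]
By \eqref{dist} and Bishop--Gromov, $\mu_s(B(x,r))\le Cr^n$. So $\int G\,d\mu_s\le C$ and $e^{-\Lambda}\mu_s(B)\le C\lambda$, where $\lambda=\Lambda^ne^{-\Lambda}$ is small. Integrating $\frac d{ds}\int G=\int\partial_sG-\int RG$ gives
\begin{equation}\label{RG}
\int_\tau^1\!\!\int RG\le C .
\end{equation}
Pair \eqref{rdt} with $Gh_j$, integrate by parts, and use $|\Rm|\le CR$ and \eqref{RG}. With $D=|\nabla h_1|+|\nabla h_2|$ this yields
\begin{equation}\label{DG}
\int_\tau^1\!\!\int GD^2\le C\delta_0^2 .
\end{equation}

The difference satisfies $(\partial_s-\Delta)v=2\Rm(v)+\operatorname{div}S+Q$, where
\[
|S|\le C(\delta_0|\nabla v|+D|v|),\qquad|Q|\le C(D|\nabla v|+D^2|v|+\delta_0R|v|).
\]
In a frame that diagonalises $v$, with eigenvalues $v_i$ and sectional curvatures $K_{ij}\ge0$,
\begin{equation}\label{alg}
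2\langle\Rm(v),v\rangle=2\sum_{i\ne j}K_{ij}v_iv_j\le2\sum_i\Ric_{ii}v_i^2\le R|v|^2 .
\end{equation}
For $u=(|v|^2+\sigma^2)^{1/2}$, $\sigma>0$, we have
\[
(\partial_s-\Delta)u^q\le qu^{q-2}\langle v,(\partial_s-\Delta)v\rangle-q(q-1)u^{q-2}|\nabla v|^2 .
\]
Multiply by $G$, integrate, and integrate the term $\operatorname{div}S$ by parts. The curvature term contributes at most $q\int RGu^q$, and the change of volume contributes $-\int RGu^q$. If $\delta_0\le c(q-1)$, Young's inequality absorbs all terms containing $\nabla v$, and we get
\[
\frac d{ds}\int Gu^q\le\int\Big(|\partial_sG|+|\Delta G|+\frac{C|\nabla G|^2}G+C(q-1)RG+\frac{CGD^2}{q-1}\Big)u^q .
\]
Let $\sigma\to0$ and put $\mathcal E(s)=\int G|v|^qd\mu_s$. Gronwall's inequality, \eqref{RG} and \eqref{DG} give
\begin{equation}\label{Lq}
\mathcal E(1)\le C\mathcal E(\tau)+C(\lambda+q-1)\sup_P|v|^q .
\end{equation}

Put $K=\sup_P|v|$ in case (a) and $K=\sup_P|v|+\e$ in case (b). The local estimates give $|\nabla v|\le CK$ near $x$ at time $1$. If $|v|(x,1)\le K/4$, we are done. Otherwise $|v|\ge\frac12|v|(x,1)$ on a $\bar g(1)$-ball of radius $c$, so $\mathcal E(1)\ge c|v|^q(x,1)$. Fix $\lambda$ and $q-1$ so small that the last term of \eqref{Lq} is then at most $\mathcal E(1)/2$. We obtain $|v|(x,1)\le C\mathcal E(\tau)^{1/q}$, which proves both statements.
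\end{proof}

\begin{cor}\label{decay}
Let $h_1,h_2$ be perturbations on $B(x,r)\times J$ with $|h_j|\le\delta_0$. Assume one of the following:
\begin{enumerate}
\item $J=[\tau,T]$, with $\|h_j(\tau)\|_{20}\le\delta_0$ and $\|v(\tau)\|_{20}\le\e$;
\item $J=(0,T]$, and $\limsup_{s\to0}\int_{B(x',r')}|v(s)|^qd\mu_s\le\e^qr'^{\,n}$ whenever $B(x',r')\subset B(x,r)$.
\end{enumerate}
Then $|v|(x,t)\le C\big(\e+e^{-r/C\sqrt t}\big)$ for all $t\in J$.
\end{cor}

\begin{proof}
Let $K(r')$ be the supremum of $|v|$ over $B(x,r')$ and times up to $t$. Lemma \ref{quarter}, with $\tau\to0$ in case (2), gives $K(r')\le\frac14K(r'+\Lambda\sqrt t)+C\e$. Iterate this inequality.
\end{proof}

\section{Uniform estimates for flows starting in the model class}\label{sec:unif}

\subsection{A local gauge}
To apply Section \ref{sec:stab}, we put a given Ricci flow into DeTurck gauge over part of a model. We restart the harmonic map heat flow on shrinking domains, in the spirit of \cite{ST,Lee}.

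\begin{prop}\label{gauge}
There is $\e_0(n,A)>0$, and for each $A'$ there is $c'(n,A,A')>0$, with the following property. Let $(M,g(t))$, $t\in[\tau,T]$, be a compact orbifold Ricci flow with $t\|\Rm\|_{20}\le A'$. Let $\psi:B(y,2r)\to M$ be an embedding of a ball of an $A$-model with $\|\psi^*g(\tau)-\bar g(\tau)\|_{20}\le\e\le\e_0$, and suppose $T\le c'r^2$.

Then there are embeddings $\psi_t:B(y,r)\to M$ with $\psi_\tau=\psi$ such that $h=\psi_t^*g(t)-\bar g(t)$ is a perturbation, $|h|\le\delta_0$, and
\begin{equation}\label{hest}
\|h\|_m\le C_m\e(t),\qquad\e(t):=\e+e^{-r/C\sqrt t},
\end{equation}
whenever $m\le10$ or $t\ge2\tau$. The constants do not depend on $A'$. Moreover, for each $a\in B(y,r/2)$ there is $a'$ with
\begin{equation}\label{drift}
\psi_t(a)=\psi(a'),\qquad d_0(a,a')\le\Psi(\e(t))\sqrt t ,
\end{equation}
and the same holds with $\psi_t$ and $\psi$ exchanged.
\end{prop}

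\begin{proof}
The tensor $h$ is a perturbation if $\dt\psi_t=d\psi_t(W)$, that is, if $\psi_t^{-1}$ solves the harmonic map heat flow from $g(t)$ to $\bar g(t)$. Let $t_j=(1+\nu)^j\tau$ and $r_j=2r-K\sqrt{t_j}$, with $\nu$ and $K$ to be chosen. Suppose that $\psi_t$ has been constructed on $B(y,r_j)\times[\tau,t_j]$ with $|h|\le\delta_0$. This holds for $j=0$.

Rescale so that $t_j=1$, and enlarge $\Lambda$ if necessary. By Lemma \ref{quarter}(b) with $h_2=0$ and the local estimates, on $B(y,r_j-\Lambda)$ we have
\[
|h(1)|\le\delta_0/4+C\e_0\le\delta_0/2,\qquad\|h(1)\|_{10}\le C .
\]
Take a cut-off function $\chi$ with bounded derivatives, supported in this ball and equal to $1$ on $B(y,r_j-2\Lambda)$. Lift $\gamma(t)=\chi\,\psi_{t_j}^*g(t)+(1-\chi)\bar g(t)$ to $\tilde N$. For $t$ near $1$, these metrics and their time derivatives are bounded in $C^{10}$ in terms of $n$, $A$ and $A'$.

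The harmonic map heat flow $f_t:(\tilde N,\gamma(t))\to(\tilde N,\bar g(t))$ with $f_1=\mathrm{id}$ exists on an interval $[1,1+\nu]$, where $\nu=\nu(n,A,A')$ \cite[\S2]{CZ}. It is $\Gamma$-equivariant by uniqueness, and it is $C(n,A,A')\nu$-close to the identity in $C^1$. If $\nu$ is small, $f_t$ is a diffeomorphism and $|(f_t)_*\gamma(t)-\bar g(t)|\le\delta_0$. So $\psi_t=\psi_{t_j}\circ f_t^{-1}$ continues the solution on $B(y,r_j-3\Lambda)$. It is smooth across $t_j$, since all spatial derivatives match and the equation holds on both sides. The choice $K(\sqrt{1+\nu}-1)=3\Lambda$ closes the induction.

For small $c'$, all the radii $r_j$ that occur exceed $3r/2$. Corollary \ref{decay} and the local estimates then give \eqref{hest}. Finally, a curve $a(s)=\psi_s^{-1}(x)$ has $\bar g(s)$-speed $|W|\le C\e(s)/\sqrt s$. Since $\bar g$ is non-increasing in time, its $\bar g(t)$-length up to time $t$ is at most $C\e(t)\sqrt t$. By \eqref{dist} it stays in $B(y,r)$ if one of its endpoints lies in $B(y,r/2)$, and \eqref{holder} gives \eqref{drift}.
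\end{proof}

\subsection{Uniform curvature estimates}
From now on $Z$ is locally modelled. A \emph{chart of size $r$} is a homeomorphism $\phi$ from a ball $B(y,8r)$ of an $A$-model onto an open subset of $Z$. By compactness, for each $\e$ and all small $r$, every point of $Z$ is the centre $\phi(y)$ of a chart of size $r$ and distortion at most $\e$. For such a chart the definition of the model class gives
\begin{equation}\label{chartclass}
(B(y,8r),\bar g(\tau),\phi)\in\cM\big(\Psi(\e),\tau,\phi(B(y,4r))\big)\quad\text{for all small }\tau .
\end{equation}

\begin{thm}\label{uniform}
Let $(M_i,g_i,\pi_i)\in\cM(\delta_i,\tau_i,Z)$ with $\delta_i,\tau_i\to0$. There is $T>0$ such that, for large $i$, the Ricci flow with $g_i(\tau_i)=g_i$ exists on $[\tau_i,T]$ and satisfies the first two bounds of \eqref{S1} uniformly in $i$. For each $\delta>0$ there is $T_\delta>0$ such that, if $t\in(0,T_\delta]$, then $(M_i,g_i(t),\pi_i)\in\cM(\delta,t,Z)$ for large $i$.
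\end{thm}

\begin{proof}
Take finitely many charts $\phi_a$ of size $r$ and small distortion $\e$ such that the sets $\phi_a(B(y_a,r/8))$ cover $Z$. For large $i$, Lemma \ref{compare} and \eqref{chartclass} give embeddings $\psi^a:B(y_a,2r)\to M_i$ with
\[
\|(\psi^a)^*g_i-\bar g_a(\tau_i)\|_{20}\le\Psi(\e)\le\e_0,\qquad d(\pi_i\psi^a,\phi_a)\le\Psi(\e)\sqrt{\tau_i}.
\]
The image of $\psi^a$ contains all points over $\phi_a(B(y_a,r))$.

As long as $t\|\Rm\|_{20}\le A'$ and $t\le c'r^2$, Proposition \ref{gauge} applies in every chart. By \eqref{drift}, the sets $\psi^a_t(B(y_a,r/2))$ cover $M_i$. So \eqref{hest} gives the volume bound and $|\Rm|\le C/t$. Shi's estimates, together with the initial derivative bounds, then give $t\|\Rm\|_{20}\le C_1$, where $C_1$ does not depend on $A'$. Choose $A'=2C_1$. By continuity, the bounds persist up to $T=c'r^2$.

For the last claim, repeat the argument with a smaller $\e$. By \eqref{drift}, $\pi_i\psi_t^a$ is within $\Psi(\e+e^{-r/C\sqrt t})\sqrt t$ of $\phi_a$. Together with \eqref{hest}, this shows that the maps $\psi_t^a$ satisfy the three conditions of the model class once $\e$ and $t/r^2$ are small.
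\end{proof}

\section{The Ricci flow out of a locally modelled space}\label{sec:sol}

This section proves Theorem \ref{general}.

\subsection{The approximating sequence}
Fix $\e\le1$. Choose $r$ so small that every point of $Z$ is the centre of a chart of size $10r$ and distortion at most $\e$, and let $\{z_a\}$ be a maximal $r$-separated set. By volume comparison in the charts, this set can be divided into at most $C(n)$ classes, each of which is $5r$-separated.

For one class, take the disjoint union of the preimages of the balls $B(z_a,2r)$ in their charts, with the metrics $\bar g_a(\tau)$. For small $\tau$ it belongs to $\cM(\Psi(\e),\tau,\bigcup_aB(z_a,r))$, the union being over that class. Applying Lemma \ref{glue} at most $C(n)$ times, we obtain an element of $\cM(\Psi(\e),\tau,Z)$. Letting $\e\to0$ produces a sequence as in Theorem \ref{uniform}.

\subsection{The limit solution}
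By \eqref{chain} the diameters of $(M_i,g_i(t))$ are bounded. So a subsequence of the flows converges, via diffeomorphisms $H_i:M\to M_i$, to a compact orbifold flow $(M,g(t))_{t\in(0,T]}$. Theorem \ref{uniform} gives \eqref{S1}. Fix a non-principal ultrafilter and put $\pi(x)=\lim\pi_i(H_i(x))$. By \eqref{chain},
\begin{equation}\label{pidist}
|d_{g(t)}(x,x')-d(\pi x,\pi x')|\le o(1)\,d(\pi x,\pi x')+C\sqrt t .
\end{equation}
Hence $\pi$ is continuous. It is also surjective: if $\pi_i(x_i)\to z$ and $x=\lim H_i^{-1}(x_i)$, then \eqref{chain} gives $d(\pi x,z)\le C\sqrt t$ for all small $t$.

To see that $\pi$ is injective, choose $t_0$ with $\Ric\ge-1/(4t)$ on $(0,t_0]$. If $\pi x=\pi x'$, then
\[
d_{g(t_0)}(x,x')\le(t_0/s)^{1/4}d_{g(s)}(x,x')\le C(t_0/s)^{1/4}\sqrt s\to0\quad\text{as }s\to0 .
\]
So $\pi$ is a homeomorphism. Identifying $M$ with $Z$ turns \eqref{pidist} into \eqref{S2}.

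\subsection{Tangent flows}
Let $g(t)$ be any solution out of $Z$, and let $t_i\to0$. By \eqref{S1}, the flows $(Z,t_i^{-1}g(t_it),p_i)$ subconverge to a complete flow with $\sec\ge0$ and $|\Rm|\le C/t$, where $C$ now depends on the solution. The limit metric is non-increasing in time, so the volume bound at late times and \eqref{dist} give Euclidean volume growth. After enlarging $A$, the limit is therefore an $A$-model.

By \eqref{S2}, its initial space is the limit of $(Z,t_i^{-1/2}d,p_i)$, and by Lemma \ref{rigid} this space determines the model. If the space is a cone, Lemma \ref{rigid} applied to its dilations shows that the model is self-similar. This proves the statements on blow-ups. It also shows that
\begin{equation}\label{solclass}
(Z,g(t),\mathrm{id})\in\cM(o(1),t,Z)\quad\text{as }t\to0 .
\end{equation}

\subsection{Uniqueness and smooth convergence}
We write $O(t^\infty)$ for a quantity that is $O(t^m)$ for every $m$.

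\begin{prop}\label{local}
Let $g_1,g_2$ be solutions out of $Z_1,Z_2$, with $Z_1$ locally modelled. Let $\iota:U_1\to U_2$ be an isometry between open subsets. Then $\iota$ is a diffeomorphism, and $\iota^*g_2(t)-g_1(t)=O(t^\infty)$ in $C^\infty_{loc}(U_1)$.
\end{prop}

\begin{proof}
Take a chart $\phi$ of size $r$ and small distortion in $U_1$, centred at a given point. For small $\tau$, Lemma \ref{compare}, \eqref{chartclass} and \eqref{solclass} give an embedding $\psi_1^\tau:B(y,2r)\to Z_1$ that is close to $\phi$ and satisfies the hypothesis of Proposition \ref{gauge}. Lemma \ref{compare} and \eqref{solclass} also give embeddings $F^\tau$, close to $\iota$, with $\|(F^\tau)^*g_2(\tau)-g_1(\tau)\|_{20}\to0$. Put $\psi_2^\tau=F^\tau\circ\psi_1^\tau$.

Apply Proposition \ref{gauge} to both embeddings. By Corollary \ref{decay}, the two perturbations differ by at most $o(1)+Ce^{-r/C\sqrt t}$ on $B(y,r/2)$, where $o(1)\to0$ as $\tau\to0$. Along a subsequence $\tau\to0$, we obtain embeddings $\psi_{1,t}$ and $\psi_{2,t}$ for $t\in(0,c'r^2]$. By \eqref{drift} they tend uniformly to $\phi$ and $\iota\phi$ as $t\to0$. By the local estimates, their perturbations differ by $O(t^\infty)$ with all derivatives.

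The maps $F_t=\psi_{2,t}\circ\psi_{1,t}^{-1}$ are defined on a fixed neighbourhood of $\phi(y)$ for small $t$, and they tend uniformly to $\iota$. They satisfy
\[
\dt F_t=dF_t(Y_t),\qquad Y_t=(\psi_{1,t})_*(W_2-W_1).
\]
Both $Y_t$ and $F_t^*g_2(t)-g_1(t)$ are $O(t^\infty)$ in every $C^m$ norm of $g_1(t)$. By Shi's estimates, these norms are comparable to those of a fixed metric up to powers of $t$. So $-Y_t$ generates, near $\phi(y)$, diffeomorphisms $\Theta_t$ with $\Theta_0=\mathrm{id}$ and $\Theta_t-\mathrm{id}=O(t^\infty)$ in $C^\infty$. The map $F_t\circ\Theta_t$ is independent of $t$, so it equals $\iota$. Both claims follow.
\end{proof}

If $Z$ is smooth near a point, a small ball about that point embeds isometrically in a closed manifold. Comparing with the classical flow on that manifold shows that the smooth structures agree, and that $g(t)$ is smooth up to $t=0$ with the given initial metric.

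If $g_1,g_2$ are two solutions out of $Z$, they have the same orbifold structure and $g_1-g_2=O(t^\infty)$ in $C^\infty$. Consider Kotschwar's energy
\[
\mathcal E(t)=\int_Z\big(t^{-2}|g_1-g_2|^2+t^{-1}|\nabla^{g_1}-\nabla^{g_2}|^2+|\Rm(g_1)-\Rm(g_2)|^2\big)d\mu_t .
\]
Since $|\nabla^m\Rm|\le C_mt^{-1-m/2}$ for both flows, the evolution inequalities of \cite{Ko} give $\mathcal E'\le C\mathcal E/t$ for small $t$. Then $t^{-C}\mathcal E$ is non-increasing and tends to $0$ as $t\to0$, so $\mathcal E=0$. Classical uniqueness covers later times. This completes the proof of Theorem \ref{general}.

\section{The Ricci flow out of iterated conical spaces}\label{sec:cones}

Let $\cC'$ be one of the four curvature cones, and put $\ell=\min\{a\in\R:\Rm+a\I\in\cC'\}$. Note that $R\ge-n(n-1)\ell$.

\begin{lem}\label{ell}
There is $C_n\ge n(n-1)$ such that, along any Ricci flow and in the barrier sense, $(\dt-\Delta)\ell\le R\ell+C_n\ell^2$ where $\ell>0$, and $(\dt-\Delta)\ell\le0$ where $\ell\le0$.
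\end{lem}

\begin{proof}
At a given point put $P=\Rm+\ell\I$. Choose $S$ in the dual cone of $\cC'$ with $\langle S,P\rangle=0$ and $\langle S,\I\rangle=1$. The curvature satisfies $(\dt-\Delta)\Rm=2Q(\Rm)$, where $Q(P,\I)=\Ric(P)\wedge\mathrm{id}$ \cite{BW}. Invariance of $\cC'$ gives $\langle S,Q(P)\rangle\ge0$. Using $-\langle S,\Rm\rangle$ as a barrier, we get
\[
(\dt-\Delta)\ell\le\beta\ell-2(n-1)\ell^2,\qquad\beta=4\langle S,\Ric(P)\wedge\mathrm{id}\rangle .
\]
Since $\Ric(P)\ge0$, we have $\Ric(P)\wedge\mathrm{id}\in\cC_{\rm cos}$. So $\beta\ge0$, which proves the second inequality.

The first inequality is \cite[Proposition 2.2]{BCRW}, except for $\cC'=\cC_{\rm cos}$. In that case $P$ is a positive combination of operators $P_\sigma=\sigma\otimes\sigma$ with $\langle S,P_\sigma\rangle=0$. For $\sigma=e_1\wedge e_2$,
\[
\operatorname{scal}(P_\sigma)\,\I-4\Ric(P_\sigma)\wedge\mathrm{id}=-2P_\sigma+2\sum_{3\le i<j}P_{e_i\wedge e_j}.
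\]
Pairing with $S$ and summing gives $\beta\le\operatorname{scal}(P)=R+n(n-1)\ell$.
\end{proof}

As $\ell$ is locally semiconvex, these inequalities also hold weakly.

\subsection{Lower curvature bounds}
In this subsection $Z$ is an iterated conical space satisfying
\begin{equation}\label{standing}
\text{each $C_p$ is the initial space of a model with $\Rm\in\cC_{\rm PIC2}$ and $t\ell\le1/(8C_n)$.}
\end{equation}
Finitely many maps $\phi_p$ of distortion at most $1$, together with smooth charts, cover $Z$. So $\mathcal H^n(B(z,r))\ge vr^n$ for some $v>0$, all $z$ and all small $r$. The same bound holds in every $C_p$, and by volume convergence it holds in the corresponding models. By (F3) these are $A$-models for a single $A$. Thus $Z$ is locally modelled.

Let $g(t)$ be the solution out of $Z$. From now on constants may depend on it. Every blow-up limit of $Z$ is Euclidean or is a pointed limit of rescalings of some $C_p$. Theorem \ref{general} therefore gives
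\begin{equation}\label{small}
\limsup_{t\to0}\,t\max\ell(t)\le1/(8C_n).
\end{equation}
Covering by balls of radius $\sqrt t$ shows that $\mu_t(B(x,r))\le Cr^n$ for $r\ge\sqrt t$.

\begin{lem}\label{growth}
Let $w\ge0$ be a weak solution of $(\dt-\Delta)w\le(R+\theta/t)w$ on $Z\times[s,t]$, where $0\le\theta\le1/4$ and $s\le t/2$. Then
\[
w(x,t)\le C(t/s)^\theta\,t^{-n/2}\int_Ze^{-d(x,y)/\sqrt t}\,w(y,s)\,d\mu_s(y).
\]
\end{lem}

\begin{proof}
Put $G=e^{-\rho/\sqrt t}$, with $\rho$ from Lemma \ref{weight}. The term $Rw$ cancels against the change of volume. So at time $s'\in[s,t]$,
\[
\frac d{ds'}\int Gw\le\Big(\frac C{\sqrt{s't}}+\frac\theta{s'}\Big)\int Gw .
\]
Integrate this, and apply the parabolic mean value inequality on $B_{g(t)}(x,\sqrt t)\times[t/2,t]$.
\end{proof}

Along the stratum of codimension two we need a bound that is linear in the distortion.

\begin{lem}\label{rate}
Let $p\in Z_{n-2}\setminus Z_{n-3}$. Suppose that $\phi_p$ is a chart of size $r$ and sufficiently small distortion $\e>0$, and that it is a diffeomorphism off $\Sigma$. Then $t\ell\le C(\e+e^{-r/C\sqrt t})$ on $B(p,r/8)\times(0,cr^2]$. The constants do not depend on $p$ or $r$.
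\end{lem}

\begin{proof}
The model is the product of $\R^{n-2}$ and the rotationally symmetric expanding surface \cite[Chapter 2]{CK}. It has $\Rm\in\cC_{\rm cos}$ and converges smoothly to the flat cone off the axis. Let $b$ be the distance from the axis, and let $\sigma>0$.

For small $\tau$, Lemma \ref{compare} gives an embedding $\psi^\tau$ with $d(\psi^\tau,\phi_p)\le\Psi(\e)\sqrt\tau$ that is $\Psi(\e)$-almost isometric at time $\tau$. Both flows converge smoothly off the axis. So if $\tau$ is small in terms of $\sigma$, then on $\{b\ge\sigma/2\}\cap B(0,4r)$ the map $\phi_p$ is also almost isometric to high order, and $\|\phi_p^*g(\tau)-\bar g(\tau)\|_{20}\le C\e$. By the centre of mass construction in Lemma \ref{compare}, we may arrange that $\psi^\tau=\phi_p$ on $\{b\ge\sigma\}$.

Apply Proposition \ref{gauge}, and then Corollary \ref{decay}(1) on balls contained in $\{b\ge\sigma\}$. Let $\sigma,\tau\to0$ along a subsequence. We obtain embeddings $\psi_t$, $t\in(0,cr^2]$, whose perturbation satisfies $|h|\le\delta_0$ and
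\[
|h|\le C\big(\e+e^{-b/C\sqrt t}\big)\quad\text{on }B(0,3r/4).
\]
As $t\to0$, the second term tends to $0$ in $L^q(\mu_t)$. So Corollary \ref{decay}(2) applies, and with the local estimates it gives $\|h\|_2\le C(\e+e^{-r/C\sqrt t})$ on $B(0,r/2)$. By \eqref{drift}, the image of this ball contains $B(p,r/8)$.
\end{proof}

\begin{lem}\label{remove}
Let $Z$ be Dini. Let $w$ be locally Lipschitz on $Z\times(0,t_0]$ and satisfy
\[
0\le w\le C(\ell_++1),\qquad(\dt-\Delta)w\le(R+C_n\ell_++C)w .
\]
Suppose that $w=O(t)$ locally uniformly on $Z\setminus\Sigma$. Then $w=0$ for small $t$.
\end{lem}

\begin{proof}
By \eqref{small}, we may shrink $t_0$ so that Lemma \ref{growth} applies with $\theta=1/4$. Also $w\le C/t$. Let $E$ be the closed set of points that have no neighbourhood on which $w=O(t^\infty)$. If $E$ is empty, letting $s\to0$ in Lemma \ref{growth} gives $w=0$. Suppose then that $E\ne\emptyset$, and put $b=d(\cdot,E)$.

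\emph{Step 1: if $U$ is open and $\int_Uw\,d\mu_s=O(\sqrt s)$, then $U\cap E=\emptyset$.} Apply Lemma \ref{growth} with $s=t^m$, for $x$ in a compact subset of $U$. The integral over $U$ contributes $O(t^{m/4-n/2})$. The rest contributes at most a power of $t$ times $e^{-c/\sqrt t}$. Since $m$ is arbitrary, the claim follows. In particular $E\subset\Sigma$.

\emph{Step 2: for every large $m$,}
\begin{equation}\label{tail}
w\le C_mt^{-1}(1+b/\sqrt t)^{-m}.
\end{equation}
This is an analogue of the local maximum principle of \cite{LT}. For $\sigma>0$ put $b_\sigma=(b-\sigma)_+$. Then $H=\sup tw\,(1+b_\sigma/\sqrt t)^m$ is finite. Given $(x,t)$, put $\lambda=b_\sigma(x)/\sqrt t$. Apply Lemma \ref{growth} with $s=t/2$, and split the integral at $d(x,y)=\lambda\sqrt t/10$. On the inner part, $b_\sigma(y)/\sqrt s\ge\frac54\lambda$. For large $\lambda$ this gives
\[
tw(x,t)(1+\lambda)^m\le CH\big((6/5)^{-m}+(1+\lambda)^me^{-\lambda/20}\big).
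\]
The right side is at most $H/2$ if $m$ is large and $\lambda\ge\lambda_m$. Hence $H\le C(1+\lambda_m)^m$, independently of $\sigma$, and \eqref{tail} follows. Fix such an $m\ge n+8$.

\emph{Step 3: codimension at least three.} Let $k$ be minimal with $E\subset Z_k$, and let $p\in E\setminus Z_{k-1}$. Near $p$, the set $Z_k$ is a bi-Lipschitz $k$-plane. So on a small neighbourhood $U$ of $p$ we have $\mu_t(U\cap\{b\le r\})\le Cr^{n-k}$ for $r\ge\sqrt t$. By \eqref{tail},
\begin{equation}\label{mass}
\int_Uw\,d\mu_t\le Ct^{(n-k)/2-1}.
\end{equation}
If $k\le n-3$, this contradicts Step 1.

\emph{Step 4: codimension two.} Let $k=n-2$. The locally compact set $E\setminus Z_{n-3}$ is the union of the sets $E_j$ of points $p'$ for which $\phi_{p'}$ is defined on $B(0,1/j)$ and $\omega_{p'}\le j\omega$ there. By Baire's theorem, we can choose $p$, $U$ and $j$ so that $E_j$ is dense in $E\cap U$. Apply Lemma \ref{rate} at the points of $E_j$, with $r=8t^{1/4}$. After shrinking $U$, we get for small $t$
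\[
\ell_++1\le a(t):=C\big(1+t^{-1}\omega(64t^{1/4})\big)\quad\text{on }U\cap\{b<t^{1/4}\}.
\]
The function $a$ is integrable near $0$, and $ta(t)\to0$. Where $b\ge t^{1/4}$, \eqref{tail} gives $w\le Ct$. So $tw\to0$ uniformly on $U$, and \eqref{tail} and the tube estimate give $\int_Uw\,d\mu_t\to0$.

By Lemma \ref{weight}, there is a cut-off function $\chi$ supported in $U$ and equal to $1$ near $p$, with $|\dt\chi|+|\Delta\chi|\le C/\sqrt t$. Using \eqref{mass}, we find
\[
\frac d{dt}\int\chi w\le Ca(t)\int\chi w+\frac C{\sqrt t}.
\]
Hence $\int\chi w\le C\sqrt t$, which again contradicts Step 1.
\end{proof}

\begin{prop}\label{preserve}
Let $Z$ be Dini and satisfy \eqref{standing}. If $\Rm(g_Z)-\kappa\I\in\cC'$ on $Z\setminus\Sigma$, then $\ell\le-\kappa$ when $\kappa\ge0$, and $\ell\le C$ when $\kappa<0$.
\end{prop}

\begin{proof}
By Lemma \ref{ell} and the maximum principle, it suffices to treat small times. On $Z\setminus\Sigma$ the flow is smooth up to $t=0$, so $\ell\le-\kappa+O(t)$ there locally uniformly.

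If $\kappa\ge0$, Lemma \ref{remove} with $w=\ell_+$ gives $\ell\le0$. Then $R\ge0$ and $\ell$ is a subsolution of the heat equation. A second application, with $w=(\ell+\kappa)_+$, gives $\ell\le-\kappa$.

Let $\kappa<0$. The function $w=(n(n-1)\kappa-R)_+$ is a subsolution of the heat equation, and $R+C_n\ell_+\ge0$. So Lemma \ref{remove} gives $R\ge n(n-1)\kappa$. Solve $\dt u=\Delta u+Ru$ with $u=2|\kappa|$ at time $\sigma$. The maximum principle and Lemma \ref{growth} with $\theta=0$ give $2|\kappa|e^{-Ct}\le u\le C$, uniformly in $\sigma$. Let $\sigma\to0$ along a subsequence, and put $\bar u=e^{C't}u$. For large $C'$ and small $t$ we have $(\dt-\Delta)\bar u\ge R\bar u+C_n\bar u^2$. So $w=(\ell-\bar u)_+$ satisfies
\[
(\dt-\Delta)w\le(R+C_n\ell_++C_n\bar u)w .
\]
On each compact subset of $Z\setminus\Sigma$, it vanishes for small $t$. Lemma \ref{remove} gives $\ell\le\bar u\le C$.
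\end{proof}

\subsection{Cones over smooth links}
Take $\cC'=\cC$ from now on. We use the convergence theorem of Hamilton and Brendle--Schoen \cite{Br}: the normalised Ricci flow of a closed manifold with curvature in the interior of $\cC_{\rm PIC2}$ converges smoothly to a metric of constant curvature. In dimensions at least three, the proof uses the maximum principle, Shi's estimates and Myers' theorem, and it applies to orbifolds; see also \cite[\S5]{BW}. In dimension two our orbifolds are manifolds.

\begin{lem}\label{smoothlink}
If $h$ is a smooth metric on $S^m$, $m\ge2$, with $\Rm(h)-\I\in\cC$, then $C(S^m,h)$ is the initial space of a manifold model with $\Rm\in\cC$.
\end{lem}

\begin{proof}
We use a continuity argument, following \cite{De}. Rescaling the metrics along the normalised Ricci flow gives a continuous path $h_s$, $s\in[0,1]$, from a round metric of curvature one to $h$, with $\Rm(h_s)-\I\in\cC$. Let $N_s$ be the model given by (F4). By (F3), these are $A$-models for a single $A$. If $s_i\to s$, every pointed limit of the $N_{s_i}$ has initial space $C(S^m,h_s)$ or $\R^{m+1}$. By Lemma \ref{rigid}, it is $N_s$ or flat. By self-similarity, $\sup_{N_s}t\ell_+$ is therefore continuous in $s$. It vanishes at $s=0$.

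It remains to show that this supremum vanishes whenever it is at most $1/(8C_{m+1})$. In that case the spherical suspension of $(S^m,h_s)$ satisfies \eqref{standing}. It has no stratum of codimension two, and $\Rm-\I\in\cC$ away from its poles. By Proposition \ref{preserve}, its solution has $\Rm\in\cC$. So does the tangent flow at a pole, which is $N_s$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use induction on $n$. The main point is that each $C(L_p)$ is the initial space of a model with $\Rm\in\cC$. If $L_p$ is a circle of length at most $2\pi$, we take the rotationally symmetric expander or the flat plane.

Suppose that $L=L_p$ has dimension $m\ge2$. By induction, there is a solution $h(t)$ out of $L$ with $\Rm(h(t))-\I\in\cC$. By the convergence theorem, the orbifold $L$ is a quotient $S^m/\Gamma$. Lift $h(t)$ to $S^m$ and apply Lemma \ref{smoothlink}. By Lemma \ref{rigid}, the group $\Gamma$ acts isometrically on the resulting model. The fixed set of a non-trivial element is the cone over its fixed set in $S^m$, or the vertex alone, so it has codimension at least three. The quotient is thus a model with $\Rm\in\cC$ and initial space $C(L,h(t))$.

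The volume of $h(t)$ does not decrease as $t$ decreases. So by (F3) these are $A$-models for a single $A$. Since $C(L,h(t))\to C(L)$ as $t\to0$, a subsequential limit is a model with $\Rm\in\cC$ and initial space $C(L)$. It is an expanding soliton by Lemma \ref{rigid}.

Taking products with $\R^k$, we see that $Z$ satisfies \eqref{standing} for $\cC$, and also for $\cC_{\rm PIC1}$. In particular $Z$ is locally modelled, and Theorem \ref{general} gives existence and parts (1) and (2). In the situation of part (3), the points $\phi_p^{-1}(p_i)$ lie on $\R^k\times\{o\}$ and tend to the origin. So $(Z,t_i^{-1/2}d,p_i)\to(C_p,0)$, and part (3) follows from Theorem \ref{general} as well. Part (5) is Proposition \ref{preserve}.

Under the hypothesis of part (4), induction shows that each link of dimension at least two carries the structure of a simply connected manifold. So $\Gamma$ is trivial, and every tangent flow is a manifold. The local group of $Z$ at $p$ is the local group of the tangent flow at its base point, so it is trivial. \qed

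\begin{thebibliography}{BCRW}

\bibitem[BCR]{BCR} R. Bamler and E. Cabezas-Rivas, proof of Petrunin's smoothing conjecture, 2026; cited after \cite{FLS}.

\bibitem[BCRW]{BCRW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[Br]{Br} S. Brendle, \emph{Ricci flow and the sphere theorem}, Grad. Stud. Math. 111, AMS, 2010.

\bibitem[BGP]{BGP} Yu. Burago, M. Gromov and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).

\bibitem[CLaiL]{CLaiL} P.-Y. Chan, Y. Lai and M.-C. Lee, \emph{Higher-dimensional flying wing steady Ricci solitons}, arXiv:2510.23005.

\bibitem[CLL]{CLL} P.-Y. Chan, L. Lavoyer and M.-C. Lee, \emph{Weak stability of Ricci flow with almost WPIC1 curvature}, arXiv:2611.16910.

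\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[CK]{CK} B. Chow and D. Knopf, \emph{The Ricci flow: an introduction}, AMS, 2004.

\bibitem[De]{De} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem[DL]{DL} A. Deruelle and T. Lamm, \emph{Weak stability of Ricci expanders with positive curvature operator}, Math. Z. 286 (2017).

\bibitem[FLS]{FLS} L. Flower, M.-C. Lee and F. Schulze, \emph{Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.

\bibitem[GS]{GS} P. Gianniotis and F. Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. 22 (2018).

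\bibitem[H]{H} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem[KL]{KL} B. Kleiner and J. Lott, \emph{Geometrization of three-dimensional orbifolds via Ricci flow}, Ast\'erisque 365 (2014).

\bibitem[KoL]{KoL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem[Ko]{Ko} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).

\bibitem[Lan]{Lan} C. Lange, \emph{Orbifolds from a metric viewpoint}, Geom. Dedicata 209 (2020).

\bibitem[Lav]{Lav} L. Lavoyer, \emph{Ricci flow from spaces with edge type conical singularities}, arXiv:2305.00344.

\bibitem[LMPS]{LMPS} N. Lebedeva, V. Matveev, A. Petrunin and V. Shevchishin, \emph{Smoothing 3-dimensional polyhedral spaces}, arXiv:1411.0307.

\bibitem[Lee]{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, preprint, 2025.

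\bibitem[LT]{LT} M.-C. Lee and L.-F. Tam, \emph{Some local maximum principles along Ricci flows}, Canad. J. Math. 74 (2022).

\bibitem[Sh]{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[Si]{Si} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem[ST]{ST} M. Simon and P. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\end{thebibliography}

\end{document}
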